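\documentclass[12pt,twoside,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\m}{\mathfrak m}
\newcommand{\hp}{\widehat\phi}
\newcommand{\tP}{\widetilde\Phi}

\begin{document}

\title[Size and zeros of partial sums of the zeta-function]
{The typical size and the zeros of partial sums of the Riemann zeta-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11M06, 11M26; Secondary 11K65, 11L07}

\begin{abstract}
We determine the typical order of magnitude of $\sum_{n\le X}n^{-\sigma-it}$
on $0\le t\le T$, for $\sigma<1/2$ and every length $X\le T$. We also prove
Harper's conjecture on the low moments of zeta sums in its full range, show
that almost all zeros of the partial sums lie near the critical line, and
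answer a question of Gonek and Ledoan.
\end{abstract}

\maketitle
\thispagestyle{empty}

The partial sums
\[
F_X(s)=\sum_{n\le X}n^{-s},\qquad s=\sigma+it,
\]
of the Riemann zeta-function have no Euler product, and to the left of the
critical line it is difficult to show that they are seldom small. Their zeros
have been studied by P.~Tur\'an~\cite{Tu}, H.~L.~Montgomery~\cite{Mo},
S.~M.~Gonek and A.~H.~Ledoan~\cite{GL}, and E.~Dubon~\cite{Du}, among others,
and their size by R.~de la Bret\`eche, M.~Munsch and G.~Tenenbaum~\cite{BMT}
and A.~J.~Harper~\cite{H2},~\cite{H3}. In this paper we find their typical
size at every length and use it to locate the zeros.

Let $\beta_X+i\gamma_X$ run over the zeros of $F_X(s)$, and let $N_X(T)$ count
those with $0<\gamma_X\le T$. For $1\le X\le T$ put
\[
\LL=\LL(X,T)=\log\log\big(10\min(X,T/X)\big).
\]

If $T\to\infty$ with $X$ fixed, then $n^{-it}$ may be replaced by a random
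multiplicative function. In that setting the low moments were found by
Harper~\cite{H1} and the limiting distribution by Gorodetsky and
Wong~\cite{GW}, and Dubon~\cite{Du} showed that the zeros concentrate at
$\sigma=1/2$ as $X\to\infty$. When $X$ is a power of $T$, only finitely many
moments agree with those of the random model. Here Harper~\cite{H2} proved an
upper bound for the low moments of $F_X(it)$ and conjectured that it is sharp
for all $X\le T$. He recently confirmed this for $X\le T^{0.499}$~\cite{H3}.
In that range it follows that $|F_X(it)|\asymp\sqrt X\LL^{-1/4}$ for a
positive proportion of $t$.

Our results are unconditional and hold throughout the range $2\le X\le T$. The
main one, Theorem~\ref{size}, says that for $\sigma<1/2$ and $\epsilon>0$,
\[
|F_X(\sigma+it)|\asymp_{\sigma,\epsilon}X^{1/2-\sigma}\LL^{-1/4}
\]
for all $t\in[0,T]$ outside a set of measure $\epsilon T$.
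Theorem~\ref{moments} proves Harper's conjecture for zeta sums.
Theorem~\ref{zeros} places almost all the zeros near the critical line, and
Corollary~\ref{question} gives the formula
\[
\sum_{\substack{0<\gamma_X\le T\\ \beta_X>\sigma}}(\beta_X-\sigma)
\sim\Big(\frac12-\sigma\Big)\frac{T}{2\pi}\log X\qquad(\sigma<1/2,\ X\to\infty)
\]
asked for at the end of \cite{GL}.

We begin with the earlier results on which we rely. Throughout, $\Gamma_j$ is a
random walk from $0$ whose steps are Gaussian with mean $0$ and variance $1/2$,
and $e(x)=e^{2\pi ix}$.

\begin{theorem}\label{known}
{\rm(i)} For $2\le X\le T$ we have $N_X(T)=\frac T{2\pi}\log X+O(T)$ and
\begin{equation}\label{right}
\sum_{0<\gamma_X\le T,\ \beta_X>1/2}(\beta_X-\tfrac12)\ll T\log\log 10X.
\end{equation}
Moreover, for fixed $\sigma<1/2$,
\begin{equation}\label{littlewood}
2\pi\sum_{0<\gamma_X\le T,\ \beta_X>\sigma}(\beta_X-\sigma)
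=\int_0^T\log|F_X(\sigma+it)|\,dt+O(T).
\end{equation}

{\rm(ii)} Uniformly for $1\le X\le T$ and $0\le q\le1$,
\begin{equation}\label{harper}
\frac1T\int_0^T|F_X(it)|^{2q}\,dt\ll\bigg(\frac X{1+(1-q)\sqrt\LL}\bigg)^q.
\end{equation}

{\rm(iii)} If $(\alpha_m)$ and $(\alpha'_n)$ are supported on $(M,2M]$ and
$(N,2N]$, and $k\ne0$ is an integer, then
\begin{equation}\label{dfi}
\sum_{(m,n)=1}\alpha_m\alpha'_n\,e\Big(\frac{k\overline m}n\Big)
\ll_\epsilon\|\alpha\|_2\|\alpha'\|_2(|k|+MN)^{3/8}(M+N)^{11/48+\epsilon}.
\end{equation}

{\rm(iv)} For $\alpha\ge1$ and $2\le b\le2\sqrt n$,
\begin{align}
\Prob(\Gamma_j\le\alpha+\log j\ \text{for }1\le j\le n)&\ll\alpha/\sqrt{n+1},
\label{ballot1}\\
\Prob(\Gamma_j\le b-j^{1/10}\ \text{for }1\le j\le n)&\gg b/\sqrt n.
\label{ballot2}
\end{align}
\end{theorem}

\begin{proof}
For (i) see Theorems 2 and 6 and the proof of Theorem 10 in the arXiv version
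of \cite{GL}. Part (ii) is \cite[Theorem 2]{H2}, part (iii) is due to Duke,
Friedlander and Iwaniec~\cite{DFI}, and \eqref{ballot1} is contained in
\cite[Probability Result 1]{H1}.

When $b=0$, the probability in \eqref{ballot2} is $\gg n^{-1/2}$ by Pemantle
and Peres \cite[Theorem 3.2]{PP}. (They omit a bounded number of initial
constraints, which Harris's inequality restores.) For $b\ge2$, the expected
number of ascending ladder epochs $k\in[0,b^2/4]$ with $\Gamma_k\le b/2$ is
$\gg b$. Consider the event that $k$ is such an epoch and that
$\Gamma_j-\Gamma_k\le-(j-k)^{1/10}$ for $k<j\le n$. These events are disjoint,
and each implies the event in \eqref{ballot2}. Summing over $k$ gives the bound.
\end{proof}

Fix a smooth, real, even function $\phi$ supported in $[-1,1]$. Write
$\phi(x)=\int\hp(h)e^{ihx}\,dh$, and normalize so that $\int\hp^{\,2}=1$. For a
completely multiplicative function $f$ of modulus one, let
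\[
U(x)=\sum_n\frac{f(n)}{\sqrt n}\,\phi(x-\log n).
\]
We write $U_t(x)$ for this sum when $f(n)=n^{-it}$. Our first aim is to show
that if $Y\le\sqrt T$, then for nearly every $t$ the sum $U_t(x)$ is not small
at \emph{some} $x=\log Y+O(1)$. Analyticity will then allow us to pass to a
prescribed length.

To do this we correlate $U$ with a test sum containing a barrier. The use of
such a test sum is Harper's idea \cite{H3}, and we also borrow from \cite{H2}
the device of conditioning on the small primes by means of polynomials. For
barriers in random Euler products see \cite{ABH} and \cite{H1}. The new point
is that the correlation, once averaged over $x$ and restricted to a likely
event, is \emph{concentrated}. This is what takes us from a positive proportion
of $t$ to nearly all $t$.

We work first with a random $f$, the values $f(p)$ being independent and
uniform on the unit circle. Let $z$, $a_0$ and $H$ be large constants, to be
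chosen in this order, and let $Y$ be large in terms of them. Put
\[
L=\log\log Y,\qquad 2\le b\le\sqrt L,\qquad a=2b+a_0.
\]
All estimates will be uniform in $b$. Let $z_j=z^{e^j}$, let $J$ be the largest
integer with $\log z_J\le L^{-20}\log Y$, and put $y=z_J$. Thus $J\sim L$.
Define
\begin{gather*}
Z_{u,v}(h)=\prod_{u<p\le v}\big(1-f(p)p^{-1/2-ih}\big)^{-1},\\
S_j(h)=\log|Z_{z,z_j}(h)|,\qquad W(h)=e^{2S_J(h)-J}.
\end{gather*}
Fix a smooth nonincreasing function $\theta$, equal to $1$ on $(-\infty,0]$ and
to $0$ on $[1,\infty)$, such that the Fourier transform of $\theta'$ is
$O(\exp(-c|\xi|^{1/2}))$ for some $c>0$. With $\ell_j=j-j^{1/10}+b$, set
\[
B(h)=\prod_{j=1}^J\theta\big(S_j(h)-\ell_j\big),\qquad
\varpi=\E\prod_{j=1}^J\theta(\Gamma_j+j-\ell_j).
\]
By Theorem~\ref{known}(iv), $\varpi\asymp b/\sqrt L$. Finally, put
\[
\lambda(h)=\frac{|h|+|h|^{-1}}{\log z},\qquad
\Lambda(h)=\lambda(h)\exp\big(-\log^{1/10}(2+\lambda(h))\big).
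\]
Note that $\Lambda$ is integrable at $0$ and decreases to $0$ pointwise as
$z\to\infty$.

\begin{lemma}\label{twopoint}
Let $0\le I\le J$ and $\alpha\ge1$. Suppose that
$\ell_j^+\in(-\infty,\infty]$ and that $\ell_j^+\le j+\log j+\alpha$ for
$1\le j\le I$. Define $B^+$ and $\varpi^+$ as above, with $\ell_j^+$ in place
of $\ell_j$. Then $\varpi^+\ll\alpha/\sqrt{I+1}$ and
\[
\E\,W(h_1)B^+(h_1)W(h_2)B(h_2)
=\varpi^+\varpi+O\bigg(\frac{\alpha e^{3b}\Lambda(h_1-h_2)}{\sqrt{J(I+1)}}\bigg).
\]
Also, $\E\,W(h)B(h)=\varpi(1+O(1/\log z))$. The constants are absolute.
\end{lemma}

\begin{proof}
Write $\lambda=\lambda(h_1-h_2)$. The prime number theorem gives
\begin{equation}\label{pnt}
\sum_{u<p\le v}p^{-1-ih}\ll\frac1{|h|\log u}+(1+|h|)e^{-c\sqrt{\log u}}.
\end{equation}
The increment of $(S_j(h_1),S_j(h_2))$ from $j$ to $j+1$ is a sum, over
$z_j<p\le z_{j+1}$, of independent centered vectors of size $O(p^{-1/2})$. By
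\eqref{pnt} and Mertens' theorem, its covariance matrix differs from half the
identity by $O(\lambda e^{-j})$. Let $g$ be a function whose derivatives of
orders $0$ to $3$ are $O(e^{3|x_1|+3|x_2|})$. Replace the summands one at a
time by Gaussians (Lindeberg's method), at a cost of
$O(\sum_{p>z_j}p^{-3/2})$, and then interpolate the covariance. We find that
the expectation of $g$ at the increment changes by
\begin{equation}\label{lindeberg}
O\big(\min(1,\lambda e^{-j})\big)
\end{equation}
when the increment is replaced by two independent copies of $\Gamma_1$.

Define
\[
\pi_j(x)=\E\prod_{j<i\le J}\theta(x+\Gamma_{i-j}+i-j-\ell_i),
\]
and define $\pi_j^+$ similarly. Since $\log i\le\log(j+1)+\log(i-j)$,
\eqref{ballot1} gives
\[
\pi_j(x)\ll(b+j+|x|)\sqrt{\frac{j+1}J},\qquad
\pi_j^+(x)\ll(\alpha+j+|x|)\sqrt{\frac{j+1}{I+1}}.
\]
In particular, this bounds $\varpi^+=\pi_0^+(0)$. Because
$\E\,e^{2\Gamma_1-1}g(\Gamma_1)=\E\,g(\Gamma_1+1)$, we have
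\begin{equation}\label{recursion}
\pi_j(x)=\E\,e^{2\Gamma_1-1}\theta(x+\Gamma_1-\ell_{j+1})\pi_{j+1}(x+\Gamma_1),
\end{equation}
and likewise for $\pi_j^+$. These are Gaussian convolutions, so the bounds for
$\pi_j$ and $\pi_j^+$ also hold for their first three derivatives.

Abbreviate $S_j(h_1)$ and $S_j(h_2)$ to $s_j^+$ and $s_j$, and put
\begin{align*}
M_j&=e^{2s_j^++2s_j-2j}\,\pi_j^+(s_j^+)\pi_j(s_j)
 \prod_{i=1}^j\theta(s_i^+-\ell_i^+)\theta(s_i-\ell_i),\\
D_j&=\frac{(j+1)e^{2s_j^++2s_j-2j}}{\sqrt{J(I+1)}}
 (\alpha+j+|s_j^+|)(b+j+|s_j|)\,\mathbf 1_{s_j\le\ell_j+1}.
\end{align*}
Then $M_0=\varpi^+\varpi$, and $\E M_J$ is the expectation we want. Conditioning
on the primes up to $z_j$ and using \eqref{lindeberg} and \eqref{recursion}, we
obtain
\[
\E M_{j+1}-\E M_j\ll\min(1,\lambda e^{-j})\,\E D_j.
\]
We have $\E e^{uS_j(h)}\ll e^{u^2j/4}$ for $1\le u\le3$. Taking
$u=2\pm1/(j+1)$ gives
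$\E\,e^{2s_j^+-j}(\alpha+j+|s_j^+|)\ll\alpha+j$. We bound the factors involving
$s_j$ pointwise, using $s_j\le\ell_j+1$. It follows that
\[
\E M_J-M_0\ll\frac{\alpha e^{3b}}{\sqrt{J(I+1)}}
\sum_{j\ge0}\min(e^j,\lambda)(j+1)^3e^{-2j^{1/10}},
\]
and the sum is $\ll\Lambda(h_1-h_2)$.

For a single point $h$, the error \eqref{lindeberg} becomes
$O(e^{-j}/\log z)$. The same argument then gives a total error
\[
\ll\frac1{\log z}\sum_{j\ge0}e^{-j}(b+j)\sqrt{\frac{j+1}J}
\ll\frac\varpi{\log z}.\qedhere
\]
\end{proof}

Next we define a smoothed indicator of the likely event mentioned above. Let
$I_0=\lfloor J/10\rfloor$ and
\[
\Phi=\prod_{j=1}^{I_0}\ \prod_{\substack{h\in e^{-2I_0}\mathbb Z\\ |h|\le L+1}}
\theta\big(S_j(h)-j-\log j-a-|h|\big).
\]

\begin{lemma}\label{cutoff}
We have $\Prob(\Phi\ne1)\ll_z e^{-2a}$ and
\[
\E\,\Phi^2W(h_1)W(h_2)B(h_2)
\ll_z\frac{(a+|h_1|)e^{3b}}L\big(1+\Lambda(h_1-h_2)\big).
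\]
\end{lemma}

\begin{proof}
We have $\E|Z_{z,z_j}(h)|^2\ll e^j$ and $\E|Z_{z,z_j}'(h)|^2\ll_z e^{3j}$. By
Sobolev's inequality, the supremum of $e^{2S_j}$ over $[k,k+1]$ therefore has
mean $\ll_z e^{2j}$. Markov's inequality gives
\[
\Prob(\Phi\ne1)\ll_z\sum_{j\ge1}\sum_{k\in\mathbb Z}j^{-2}e^{-2a-2|k|}\ll e^{-2a}.
\]

For $j\le I_0$ and fixed $\nu$, Hoeffding's inequality gives
$\|S_j'(h)\|_\nu\ll_{z,\nu}e^{I_0}$ and $\|S_j''(h)\|_\nu\ll_{z,\nu}e^{2I_0}$.
Apply Sobolev's inequality to $|S_j'|^\nu$. Outside an event of probability
$\ll_{z,\nu}L^2e^{(1-\nu)I_0}$, we then have $|S_j'(h)|\le e^{2I_0}$ for all
$j\le I_0$ and $|h|\le L+1$. Since $\|W(h)\|_4\le(\log Y)^{O(1)}$, the
exceptional event makes an acceptable contribution if $\nu$ is large enough.
Off this event, $\Phi\ne0$ implies that
\[
S_j(h)\le j+\log j+a+|h|+3\qquad(j\le I_0,\ |h|\le L).
\]
For $|h_1|\le L$ we may thus use Lemma~\ref{twopoint} with $I=I_0$,
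$\alpha=a+|h_1|+3$, and $\ell_j^+$ as large as is allowed. For $|h_1|>L$ we
discard $\Phi$ and use the lemma with $I=0$, $\alpha=1$ and $B^+=1$.
\end{proof}

Extend $f$ multiplicatively to the positive rationals. A \emph{polynomial of
height at most $M$} is a linear combination of the $f(m/n)$ with $m,n\le M$. It
is \emph{short} if it involves only primes up to $y$ and has height at most
$Y^{1/L}$. A random variable is \emph{negligible} if, for each fixed $\nu$, its
$L^\nu$ norm decays faster than every power of $1/\log Y$. Our Euler products
have $L^\nu$ norms $(\log Y)^{O_\nu(1)}$, so multiplying by them preserves
negligibility.

\begin{lemma}\label{short}
There are short polynomials $\widetilde B$, $\tP$ and $\widetilde Z$, the first
two real-valued, which differ negligibly from $B(0)$, $\Phi$ and $Z_{1,y}(0)$,
respectively.
\end{lemma}

\begin{proof}
Each of $B(0)$ and $\Phi$ has the form $\prod_{i\le D}\theta(s_i-c_i)$, where
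$D\le\log Y$ and each $s_i$ is some $S_j(h)$. Let $P$ bound the primes
involved. Deleting the terms $p^k$ with $k>L^2$ from the series for $s_i$
causes a negligible error. By truncating the Fourier transform, we may also
replace $\theta$ by a real function $\theta_0$ of exponential type $L^3$ with
$\|\theta-\theta_0\|_\infty\ll\exp(-c'L^{3/2})$.

The function $g(u)=\prod_i\theta_0(us_i-c_i)$ is $O(1)$ on the real line and
has exponential type at most $L^3\sum|s_i|$. By Bernstein's inequality,
\[
g(1)=\sum_{k<M}\frac{g^{(k)}(0)}{k!}+O\bigg(\frac{(L^3\sum|s_i|)^M}{M!}\bigg).
\]
Take $M=\lceil D^2L^8\rceil$. Hoeffding's inequality gives
$\|s_i\|_{\nu M}\ll\sqrt{\nu ML}$, so the remainder has $L^\nu$ norm at most
$(O(\nu/L))^{M/2}$ and is negligible. The main term is a real polynomial of
height at most $P^{L^2M}$. For $B(0)$ we have $D\le L$ and $P=y$. For $\Phi$ we
have $D\ll L^2e^{2I_0}$ and $\log P=e^{I_0}\log z$. In both cases the
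polynomial is short.

For $\widetilde Z$, truncate the Dirichlet series of $Z_{1,y}(0)$ at $Y^{1/L}$.
By Rankin's trick with exponent $1/\log y$, the $2k$th moment of the tail is at
most
\[
\sum_{\substack{n>Y^{1/L}\\ p\mid n\Rightarrow p\le y}}\frac{d_k(n)^2}n
\ll_k e^{-L^{19}}(\log Y)^{O_k(1)}.\qedhere
\]
\end{proof}

By Parseval's identity, the coefficients of these polynomials are
$\ll(\log Y)^{O(1)}$. Define $\widetilde B(h)$ and $\widetilde Z(h)$ by
replacing $f(n)$ with $f(n)n^{-ih}$, and write
\[
C(h)=\widetilde B(h)|Z_{1,z}(h)|^{-2}=\sum_\rho c_\rho f(\rho)\rho^{-ih}.
\]
Here $\rho$ runs over rationals of height $Y^{o(1)}$. Our test sum is
\[
V(x)=\sum_\rho c_\rho f(\rho)U(x-\log\rho).
\]
Fix a smooth probability density $\mu_0$ supported in $[-1,1]$, and let $\mu$
be the measure with density $H^{-1}\mu_0((x-\log Y)/H)$. Thus
\[
\widehat\mu(h):=\int e^{ihx}\,d\mu(x)\ll(1+H|h|)^{-2}.
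\]
We consider the polynomials
\[
Q=\int U(x)\overline{V(x)}\,d\mu(x),\qquad
Q^*_\tau=\int U(\tau-x)V(x)\,d\mu(x),
\]
where $1.9\log Y\le\tau\le2.1\log Y$. The second will be needed only when $Y$
is close to $\sqrt T$. Put
\[
\delta_y=\prod_{p\le y}(1-1/p),\qquad
\m=2\pi\delta_ye^J\varpi\asymp_z b/\sqrt L.
\]

\begin{lemma}\label{model}
Given $\eta>0$, we can choose $z$, $a_0$ and $H$, depending only on $\eta$, so
that for all large $Y$
\begin{gather*}
\E(\tP-1)^2\le\eta,\qquad |\E\,\tP Q-\m|\le\eta\m,\qquad
\int\E|\tP V(x)|^2\,d\mu(x)\ll_\eta\m,\\
\E|\tP(Q-\m)|^2+\E|\tP Q_\tau^*|^2\le\eta e^{4b}\m^2.
\end{gather*}
\end{lemma}

\begin{proof}
We omit negligible errors. In particular we may replace $\tP$ by $\Phi$, and
the first assertion follows from Lemma~\ref{cutoff} once $a_0$ is large in
terms of $z$. Put $R(h)=Z_{y,Y^2}(h)$ and $A(h)=C(h)\widetilde Z(h)$. By
Fourier inversion and Lemma~\ref{short},
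\begin{gather*}
V(x)=\int\hp(h)e^{ihx}A(h)R(h)\,dh,\\
Q=\iint K\,R(h_1)\overline{R(h_2)}\,dh_1dh_2,\qquad
Q_\tau^*=\iint K^*R(h_1)R(h_2)\,dh_1dh_2,
\end{gather*}
where
\begin{align*}
K(h_1,h_2)&=\hp(h_1)\hp(h_2)\widehat\mu(h_1-h_2)\widetilde Z(h_1)\overline{A(h_2)},\\
K^*(h_1,h_2)&=\hp(h_1)\hp(h_2)\widehat\mu(h_2-h_1)e^{ih_1\tau}\widetilde Z(h_1)A(h_2).
\end{align*}
Since $\widetilde Z$ and $A$ have height $Y^{o(1)}$, the transform
\[
\mathcal K(u_1,u_2)=\iint K(h_1,h_2)e^{-ih_1u_1+ih_2u_2}\,dh_1dh_2
\]
is supported in $[\frac12\log Y,\frac32\log Y]^2$. The same holds for the
transform of $K^*$ against $e^{-ih_1u_1-ih_2u_2}$. In particular, $K$ and $K^*$
have integral zero in each variable separately.

Let $\E'$ denote expectation over the $f(p)$ with $p>y$. Below, $g$ and $g'$
run over the integers exceeding $1$ whose prime factors all lie in $(y,Y^2]$.
The upper bound sieve shows that $\sum_{e^k<g\le e^{k+1}}1/g\ll1/\log y$ for
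every $k$. Hence, by Sobolev's inequality,
\begin{equation}\label{sieve}
\sum_g\frac{|\mathcal G(\log g)|^2}g
\ll\frac1{\log y}\int\big(|\mathcal G(u)|^2+|\mathcal G'(u)|^2\big)\,du
\end{equation}
for smooth $\mathcal G$. The constant term of $R$ contributes nothing to
$V(x)$, so \eqref{sieve} and Plancherel's theorem give
\[
\E'|V(x)|^2\ll\frac1{\log y}\int\hp(h)^2(1+h^2)|A(h)|^2\,dh.
\]
As $|A|^2/\log y\ll_z WB$, the third assertion follows from
Lemma~\ref{twopoint}.

\emph{The conditional mean.} We have
$\E'R(h_1)\overline{R(h_2)}=1+\kappa(h_1-h_2)$, where
$\kappa(h)=\sum_gg^{-1-ih}$. By the fundamental lemma of the sieve, the number
of $g\le u$ is $\delta_yu(1+O(e^{-L^2}))$ for $Y^{1/2}\le u\le Y^{3/2}$. Thus
\[
\E'Q=\sum_g\frac{\mathcal K(\log g,\log g)}g
=2\pi\delta_y\int K(h,h)\,dh=\frac\m\varpi\,\mathcal Q,
\]
where $\mathcal Q=\int\hp(h)^2W(h)B(h)\,dh$. Lemma~\ref{twopoint}, with
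$B^+=B$, $I=J$ and $\alpha=b$, shows that
$\E\mathcal Q=\varpi(1+O(1/\log z))$ and
\[
\E(\mathcal Q-\varpi)^2\ll\varpi^2\bigg(\frac1{\log z}
+e^{4b}\iint\hp(h_1)^2\hp(h_2)^2\Lambda(h_1-h_2)\,dh_1dh_2\bigg).
\]
By dominated convergence we can fix $z$ so that
\begin{equation}\label{mean}
|\E Q-\m|\le\tfrac14\eta\m,\qquad \E|\E'Q-\m|^2\le\tfrac14\eta e^{4b}\m^2.
\end{equation}
By Lemma~\ref{cutoff} and the Cauchy--Schwarz inequality,
$\E(1-\Phi)\mathcal Q\ll_z e^{2b-a}\varpi=e^{-a_0}\varpi$. We now fix $a_0$
large enough to give the first two assertions.

\emph{The conditional variance.} We claim that
\begin{equation}\label{variance}
\begin{split}
&\E'|Q-\E'Q|^2+\E'|Q_\tau^*|^2\\
&\quad\ll\frac1{\log^2y}\iint|K|^2(1+h_1^2)(1+h_2^2)
\big(1+L^{82}\omega(h_1-h_2)\big)\,dh_1dh_2,
\end{split}
\end{equation}
where $\omega(h)=(1+|h|\log y)^{-1}$. Computing the Euler factors
(Ramanujan's identity), we find that
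\[
\E'R(h_1)\overline{R(h_2)R(h_3)}R(h_4)=\big(1+O(1/y)\big)
\prod_{i=1,4}\ \prod_{j=2,3}\big(1+\kappa(h_i-h_j)\big).
\]
To obtain $\E'|Q|^2$ we integrate this against
$K(h_1,h_2)\overline{K(h_3,h_4)}$. The term $O(1/y)$ is negligible. Expand the
product, and regard each factor $\kappa(h_i-h_j)$ as an edge $ij$ of a
four-cycle. A term with an isolated vertex integrates to zero. There remain two
perfect matchings and the terms with at least three edges.

The matching $\{12,34\}$ gives $|\E'Q|^2$. The matching $\{13,24\}$ gives
\[
\sum_{g,g'}\frac{|\mathcal K(\log g,\log g')|^2}{gg'},
\]
which is acceptable by \eqref{sieve} in each variable and Plancherel's theorem.

In the other terms we may assume that all $|h_i|\le\log Y$, because $\hp$
decays rapidly. For $|h|\le2\log Y$, Mertens' theorem and \eqref{pnt} give
$\kappa(h)\ll L^{20}\omega(h)$, and the integral of $\omega$ over this range is
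$\ll L/\log y$. If there is a fourth edge, bound it by $O(L^{20})$. The other
three form a path through all four vertices. Now use
\[
|K(h_1,h_2)K(h_3,h_4)|\le|K(h_1,h_2)|^2+|K(h_3,h_4)|^2.
\]
By symmetry it suffices to treat the first term. Some edge $ij$ on the part of
the path joining $1$ to $2$ satisfies $|h_i-h_j|\ge|h_1-h_2|/3$, and so
contributes $O(L^{20}\omega(h_1-h_2))$. The remaining two edges connect each of
the vertices $3$ and $4$ to $\{1,2\}$. Integrating them over $h_3$ and $h_4$
gives $O(L^{42}/\log^2y)$. This proves \eqref{variance} for $Q$.

For $Q_\tau^*$ the edges join $\{1,2\}$ to $\{3,4\}$. The matching $\{14,23\}$
is bounded by the matching $\{13,24\}$, by the Cauchy--Schwarz inequality in
$(g,g')$. Since $|K^*|=|K|$, the rest of the argument is unchanged.

Now multiply \eqref{variance} by $\Phi^2$, which depends only on primes up to
$y$, and take expectations. We have
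\[
|\widetilde Z(h_1)A(h_2)|^2\ll_z W(h_1)W(h_2)B(h_2)\log^2y.
\]
By Lemma~\ref{cutoff}, the result is therefore
\[
\ll_z\frac{a_0e^{4b}}L
\int\frac{(1+\Lambda(h))(1+L^{82}\omega(h))}{(1+H|h|)^4}\,dh.
\]
The range $|h|\le L^{82}/\log y$ contributes $\ll_z L^{82}\exp(-cL^{1/10})=o(1)$
to the integral. The rest is at most $2\int(1+\Lambda(h))(1+H|h|)^{-4}dh$,
which is independent of $Y$ and tends to $0$ as $H\to\infty$. Since
$1/L\ll_z\m^2$, a large choice of $H$ together with \eqref{mean} gives the last
assertion.
\end{proof}

We now return to $f(n)=n^{-it}$. Fix a smooth probability density $\Psi$
supported in $[1,2]$, put $\Psi^*(\xi)=\int\Psi(u)e^{-iu\xi}du$, and let $\E_T$
denote integration against $T^{-1}\Psi(t/T)\,dt$. Then
$\E_Tf(r)=\Psi^*(T\log r)$. Consequently
\begin{equation}\label{diagonal}
\E_TP=\E P+O(T^{-1})
\end{equation}
for every polynomial $P$ of height at most $T^{0.99}$ with coefficients
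$\ll T^{O(1)}$. This does not apply to $|\tP Q|^2$ when $Y$ is near $\sqrt T$.
In that case we use Kloosterman fractions, as Bettin, Chandee and
Radziwi\l\l~\cite{BCR} did for the twisted second moment of $\zeta(s)$.

\begin{lemma}\label{transfer}
If $T^{0.49}<Y\le T^{1/2}$, then
\[
\E_T|\tP Q|^2\le\E|\tP Q|^2+\sup_\tau\E|\tP Q_\tau^*|^2+O(T^{-1/100}).
\]
\end{lemma}

\begin{proof}
Write $\tP\,\overline{V(x)}=\sum_rv_r(x)\overline{f(r)}$. This is a sum of terms
with $r=n\rho$, where $n=Y^{1+o(1)}$ and $\rho$ runs over $T^{o(1)}$ rationals
of height $T^{o(1)}$. Each term has coefficient $\ll Y^{-1/2+o(1)}$. We have
\begin{equation}\label{square}
|\tP Q|^2=\iint\sum_{r,r'}v_r(x)\overline{v_{r'}(x')}\,
f(r'/r)U(x)\overline{U(x')}\,d\mu(x)\,d\mu(x').
\end{equation}
Let $r'/r=n_1/n_2$ in lowest terms, so that $n_1,n_2\le Y^{1+o(1)}$, and put
\[
w(u)=\phi(x-\log n_2u)\,\phi(x'-\log n_1u).
\]
The $\E_T$-mean of $f(r'/r)U(x)\overline{U(x')}$ is
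\begin{equation}\label{twisted}
\sum_{m_1,m_2}\frac{\phi(x-\log m_1)\phi(x'-\log m_2)}{\sqrt{m_1m_2}}\,
\Psi^*\Big(T\log\frac{n_1m_1}{n_2m_2}\Big).
\end{equation}
Put $d=n_1m_1-n_2m_2$. The terms with $d=0$ contribute exactly $\E|\tP Q|^2$.
We shall show that, with a total error $O(T^{-1/100})$, the terms with $d\ne0$
may be replaced by
\begin{equation}\label{zero}
\frac1{\sqrt{n_1n_2}}\int_0^\infty w(u)\sum_{d\ne0}
\Psi^*\Big(\frac{Td}{n_1n_2u}\Big)\frac{du}u.
\end{equation}

Let $\epsilon$ be a small constant, and note that $m_1,m_2\asymp Y$. If
$\min(n_1,n_2)<T^{1/2-2\epsilon}$, then both \eqref{zero} and the sum of the
terms with $d\ne0$ are $O(T^{-10})$. So suppose that
$n_1,n_2\ge T^{1/2-2\epsilon}$, which forces $Y\ge T^{1/2-3\epsilon}$. In both
expressions we may assume that $|d|\le T^\epsilon$, and then \eqref{twisted}
has $T^{O(\epsilon)}$ terms. With $u=m_1/n_2$ we have
$m_2=n_1u(1-d/(n_1m_1))$, so the summand equals
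\[
\frac{w(u)}{u\sqrt{n_1n_2}}\Psi^*\Big(\frac{Td}{n_1n_2u}\Big)
+O\big(Y^{-1}T^{-1+O(\epsilon)}\big).
\]
Since $\sum_r|v_r(x)|\le Y^{1/2+o(1)}$, these errors contribute
$O(T^{-1+O(\epsilon)})$ in all. For given $d$, the variable $u$ runs over
$d\overline{n_1}/n_2+\mathbb Z$. Poisson summation turns the sum over $u$ into
\[
\sum_{l\in\mathbb Z}e\Big(\frac{ld\,\overline{n_1}}{n_2}\Big)\frac1{\sqrt{n_1n_2}}
\int_0^\infty w(u)\Psi^*\Big(\frac{Td}{n_1n_2u}\Big)e(-lu)\frac{du}u.
\]
The terms with $l=0$ give \eqref{zero}. On the support of $w$ we have
$u\asymp Y/n_2\ge T^{-o(1)}$, so integration by parts disposes of the terms
with $|l|>T^\epsilon$.

For the remaining terms, write $r=n\rho$, $r'=n'\rho'$ and $\rho'/\rho=k_1/k_2$
in lowest terms. Fix $\rho$, $\rho'$, $d$, $l$ and
$k=(k_1n',k_2n)\le T^{3\epsilon}$. There are $T^{O(\epsilon)}$ choices. Now
$n_1=k_1n'/k$ determines $n'$, and $n_2=k_2n/k$ determines $n$, and the only
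joint condition on them is $(n_1,n_2)=1$. Fix also $x$, $x'$ and
$u=T^{O(\epsilon)}$. Then $w(u)$ is a function of $n_1$ times a function of
$n_2$. We separate the variables in $\Psi^*$ by Mellin inversion, writing
$\Psi^*(\pm\xi)=\int\mathcal M_\pm(v)\xi^{-1-iv}dv$ with $\mathcal M_\pm$
integrable. After a dyadic decomposition we are left with sums of the form
\eqref{dfi}, having lengths $T^{1/2+O(\epsilon)}$ and
$\|\alpha\|_2\|\alpha'\|_2\le T^{-1/2+O(\epsilon)}$. Their total is
\[
\ll T^{-1/2+3/8+11/96+O(\epsilon)}=T^{-1/96+O(\epsilon)},
\]
which is acceptable.

It remains to evaluate \eqref{zero}. We add and subtract the term $d=0$, apply
Poisson summation in $d$, and substitute $t=2\pi kn_1n_2u$ in the $k$th dual
term. This shows that \eqref{zero} equals
\[
\frac1T\int\Psi\Big(\frac tT\Big)\sum_{k\ge1}
\frac{w(t/2\pi kn_1n_2)}{k\sqrt{n_1n_2}}\,dt
-\frac1{\sqrt{n_1n_2}}\int_0^\infty w(u)\frac{du}u.
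\]
Put $\tau=\log(t/2\pi)$. Since $\phi$ is even, the sum over $k$ is
\[
\E\,f(r'/r)\overline{U(\tau-x)}U(\tau-x').
\]
When summed as in \eqref{square}, the first term therefore gives an average
over $t$ of $\E|\tP Q_\tau^*|^2$. The second gives
\[
-\int\sum_{r,r'}\frac{\xi_r(u)\overline{\xi_{r'}(u)}}{\sqrt{n_1n_2}}\,du,\qquad
\xi_r(u)=\int v_r(x)\phi(x-\log r-u)\,d\mu(x).
\]
The kernel
$(n_1n_2)^{-1/2}=\prod_pp^{-|\operatorname{ord}_pr-\operatorname{ord}_pr'|/2}$
is positive semidefinite, because the numbers $p^{-|k|/2}$ are the Fourier
coefficients of a Poisson kernel. The second contribution is thus at most zero,
and the lemma follows.
\end{proof}

We can now prove the lower bound for smoothed sums.

\begin{theorem}\label{smooth}
For each $\epsilon\in(0,1)$ there are constants $H$ and $Y_0$ with the
following property. Let $Y_0\le Y\le\sqrt T$, $L=\log\log Y$ and
$\mathcal U_t=\max_{|x-\log Y|\le H}|U_t(x)|$. Then
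$\mathcal U_t\gg_\epsilon L^{-1/4}$ for all $t\in[T,2T]$ outside a set of
measure $\epsilon T$. Moreover, uniformly for $1/2\le q\le1$,
\[
\frac1T\int_T^{2T}\mathcal U_t^{2q}\,dt\gg_\epsilon\big(1+(1-q)\sqrt L\big)^{-q}.
\]
\end{theorem}

\begin{proof}
Choose $\Psi$ with $\Psi\ge1$ on $[1+\epsilon/4,2-\epsilon/4]$, and apply
Lemma~\ref{model} with $\eta$ a small multiple of $\epsilon$. The polynomials
$\tP$, $\tP^2$, $\tP Q$, $\tP^2Q$ and $|\tP V(x)|^2$ have height at most
$Y^{1+o(1)}$, so \eqref{diagonal} applies to them. It applies to $|\tP Q|^2$
if $Y\le T^{0.49}$, and otherwise we use Lemma~\ref{transfer}. Writing
$\mathcal V=(\int|\tP V(x)|^2d\mu(x))^{1/2}$, we obtain
\begin{gather*}
\E_T(\tP-1)^2\le2\eta,\qquad|\E_T\tP Q-\m|\le2\eta\m,\qquad
\E_T\mathcal V^2\ll_\eta\m,\\
\E_T|\tP(Q-\m)|^2\le2\eta e^{4b}\m^2.
\end{gather*}
Note also that $|\tP Q|\le\mathcal U_t\mathcal V$.

First take $b=2$. Outside a set of $\E_T$-measure $O(\eta)$ we have
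$\tP\ge1/2$, $|\tP(Q-\m)|\le\m/4$ and $\mathcal V^2\ll_\eta\m$. Then
$|\tP Q|\ge\m/4$, and so $\mathcal U_t\gg_\eta\sqrt\m$. This proves the first
assertion.

Next take $b=\min(\sqrt L,1/(1-q))$. By H\"older's inequality,
\[
\m\ll\E_T|\tP Q|\le(\E_T\,\mathcal U_t^{2q})^{1/2}(\E_T\mathcal V^2)^{q/2}
(\E_T|\tP Q|^2)^{(1-q)/2}.
\]
Hence $\E_T\,\mathcal U_t^{2q}\gg_\eta e^{-4b(1-q)}\m^q\gg\m^q$, which is the
second assertion.
\end{proof}

The functional equation extends this to all lengths. Define
\[
\mathcal N_t=\frac1{\sqrt X}\int_{-\infty}^\infty\frac{|F_X(it+iu)|}{(1+|u|)^3}\,du.
\]

\begin{corollary}\label{local}
Let $2\le X\le T$ and $0<\epsilon<1$. Then $\mathcal N_t\gg_\epsilon\LL^{-1/4}$
for all $t\in[0,T]$ outside a set of measure $2\epsilon T$. Moreover, uniformly
for $1/2\le q\le1$,
\[
\frac1T\int_{T/4}^{T/2}\mathcal N_t^{2q}\,dt\gg\big(1+(1-q)\sqrt\LL\big)^{-q}.
\]
\end{corollary}

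\begin{proof}
If $X$ is bounded, then $\mathcal N_t\gg1$ for every $t$, since all norms on
the Dirichlet polynomials of a given length are equivalent. So let $X$ be large
in terms of $\epsilon$. Put $\phi_1(v)=e^{v/2}\phi(v)$. For $x\le\log X-1$,
\[
U_t(x)=e^{-x/2}\int\widehat{\phi_1}(u)e^{iux}F_X(it+iu)\,du.
\]
Consequently
\begin{equation}\label{window}
U_t(x)\ll_\epsilon\mathcal N_t\qquad\text{if}\quad
\log X-O_\epsilon(1)\le x\le\log X-1.
\end{equation}

We apply Theorem~\ref{smooth} on each interval $[T',2T']$ with $T'=T/2^k$,
$k\ge1$ and $T'\ge\epsilon T/4$. If $X\le e^{H+1}\sqrt{T'}$, take
$Y=Xe^{-H-1}$. Then $\mathcal U_t\ll_\epsilon\mathcal N_t$ by \eqref{window}.

Otherwise take $Y=\max(Y_0,e^{H+1}T'/X)$, which is at most $\sqrt{T'}$. For
$t\in[T',2T']$ and $x\le2\log T$, Mellin inversion gives
\[
U_t(x)=\int\hp(h)e^{ihx}\zeta(\tfrac12+it+ih)\,dh+O_\epsilon(T^{-1}),
\]
where the error comes from the pole. Write $\zeta(s)=\chi(s)\zeta(1-s)$. By
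Stirling's formula,
\[
\chi(\tfrac12+it+ih)=\chi(\tfrac12+it)(t/2\pi)^{-ih}+O\big((1+h^2)/t\big).
\]
Using the bound $\zeta(\frac12+iv)\ll1+|v|^{1/2}$, we deduce that
\[
|U_t(x)|=\big|U_t\big(\log(t/2\pi)-x\big)\big|+O_\epsilon(T^{-1/2})
\]
for $|x-\log Y|\le H$. For such $x$, the point $\log(t/2\pi)-x$ lies in the
range of \eqref{window}.

In both cases, then, $\mathcal U_t\ll_\epsilon\mathcal N_t+T^{-1/2}$ and
$Y\asymp_\epsilon\min(X,T/X)$. The first assertion follows on summing over
$T'$. For the second, take $\epsilon=1/2$ and $T'=T/4$.
\end{proof}

We come to the main result.

\begin{theorem}\label{size}
Let $\epsilon>0$, and let $\Sigma$ be a compact subset of $(-\infty,1/2)$.
There is a constant $C=C(\epsilon,\Sigma)$ such that, whenever $2\le X\le T$
and $\sigma\in\Sigma$,
\[
\frac1C\,\frac{X^{1/2-\sigma}}{\LL^{1/4}}\le|F_X(\sigma+it)|
\le C\,\frac{X^{1/2-\sigma}}{\LL^{1/4}}
\]
for all $t\in[0,T]$ outside a set of measure at most $\epsilon T$.
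\end{theorem}

\begin{proof}
It suffices to obtain an exceptional set of measure $O(\epsilon T)$. Put
\[
G_t(w)=X^{-w}F_X(\tfrac12+it-w),
\]
and fix $v_0$ with $0<v_0<\min(1/2,\,1/2-\max\Sigma)$. By partial summation,
$|G_t(w)|\le(1+|w|)\,\Xi_t$ for $\Re w\ge v_0$, where
\[
\Xi_t=\frac{|F_X(it)|}{\sqrt X}
+\int_1^X\frac{|F_x(it)|}{\sqrt x}\Big(\frac xX\Big)^{v_0}\frac{dx}x.
\]
Let $M=\min(X,T/X)$. For $X/\sqrt M\le x\le X$ we have $\LL(x,T)\gg\LL$. Hence
\eqref{harper}, with $q=1/2$, shows that the mean of $\Xi_t$ on $[0,T]$ is
$\ll_\Sigma\LL^{-1/4}+M^{-v_0/2}\ll_\Sigma\LL^{-1/4}$.

Combining this with Corollary~\ref{local}, we find a constant
$C_1=C_1(\epsilon,\Sigma)$ such that, for $t$ outside a set of measure
$3\epsilon T$, the function $g=\LL^{1/4}G_t$ satisfies
\begin{equation}\label{family}
|g(w)|\le C_1(1+|w|)\quad(\Re w>v_0),\qquad
\int\frac{|g(\frac12+iu)|}{(1+|u|)^3}\,du\ge\frac1{C_1}.
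\end{equation}
This gives the upper bound. By Montel's theorem and dominated convergence, the
analytic functions on $\Re w>v_0$ that satisfy \eqref{family} form a compact
family, and this family does not contain $0$.

We claim that there is a $c>0$ such that
\begin{equation}\label{sublevel}
\operatorname{meas}\big\{u\in[-1,1]:|g(\tfrac12-\sigma-iu)|<c\big\}\le\epsilon
\end{equation}
for every $g$ in the family and every $\sigma\in\Sigma$. If not, take
counterexamples with $c\to0$ and pass to a subsequence along which $g$ and
$\sigma$ converge. The limit function belongs to the family and vanishes on a
subset of a vertical segment of measure at least $\epsilon$. This is
impossible.

Let $\mathcal B$ be the set of $t\in[0,T]$ with
$|F_X(\sigma+it)|<cX^{1/2-\sigma}\LL^{-1/4}$. Since
\[
|G_t(\tfrac12-\sigma-iu)|=X^{\sigma-1/2}|F_X(\sigma+it+iu)|,
\]
Fubini's theorem and \eqref{sublevel} give
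\[
\operatorname{meas}\mathcal B\le
\int_0^T\operatorname{meas}\{u\in[-1,1]:t+u\in\mathcal B\}\,dt\le7\epsilon T.
\qedhere
\]
\end{proof}

\noindent{\bf Remark.} By Hurwitz's theorem, the same compactness shows that
for $t$ outside a set of measure $\epsilon T$, only $O_{\epsilon,\Sigma}(1)$
zeros satisfy $\beta_X\in\Sigma$ and $|\gamma_X-t|\le1$.

\medskip
Next we show that \eqref{harper} is sharp, as conjectured in \cite{H2}.

\begin{theorem}\label{moments}
For large $T$, uniformly for $1\le X\le T$ and $0\le q\le1$,
\[
\frac1T\int_0^T\bigg|\sum_{n\le X}n^{it}\bigg|^{2q}dt
\asymp\bigg(\frac X{1+(1-q)\sqrt\LL}\bigg)^q.
\]
\end{theorem}

\begin{proof}
Only the lower bound is needed, and we may assume that $X\ge2$. For $q\le1/2$
it follows from Theorem~\ref{size} with $\sigma=0$ and $\epsilon=1/2$. For
$q\ge1/2$, apply Minkowski's inequality to the part $|u|\le T/4$ of the
integral defining $\mathcal N_t$, and estimate the rest trivially. This gives
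\[
\bigg(\frac1T\int_{T/4}^{T/2}\mathcal N_t^{2q}\,dt\bigg)^{1/2q}
\ll\frac1{\sqrt X}\bigg(\frac1T\int_0^T|F_X(it)|^{2q}\,dt\bigg)^{1/2q}+T^{-3/2},
\]
and we appeal to Corollary~\ref{local}.
\end{proof}

We turn to the zeros. By \eqref{right}, few of them lie much to the right of
the critical line. We can now say the same of the left.

\begin{theorem}\label{zeros}
Suppose that $X\le T$ and $X\to\infty$, and let $\psi=\psi(X)\to\infty$
arbitrarily slowly. Then all but $o(N_X(T))$ of the zeros with
$0<\gamma_X\le T$ satisfy
\[
\Big|\beta_X-\frac12\Big|\le\frac{\psi\log\log X}{\log X}.
\]
\end{theorem}

\begin{proof}
Put $\delta=\psi\log\log X/\log X$. By \eqref{right}, there are $o(T\log X)$
zeros with $\beta_X>1/2+\delta$.

We have $|F_X(s)|\asymp1$ for $\sigma\ge7/4$, and $F_X(s)\ll X^{O(1)}$ in any
disc of bounded radius about $2+it$. By Jensen's formula, $O(\log X)$ zeros
$\rho$ lie within distance $6$ of $2+it$. Integrating the formula of
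\cite[Section 3.9, Lemma $\alpha$]{Ti}, we obtain
\[
\log|F_X(s)|=\sum_\rho\log|s-\rho|+O(\log X)\qquad(|s-2-it|\le3),
\]
where the sum is over these zeros. For $\sigma=0$ and $\sigma=1/4$, the
function $\log|F_X(\sigma+it)|/\log X$ thus has bounded mean square on $[0,T]$.
By Theorem~\ref{size} it tends to $1/2-\sigma$ in normalized measure, so its
mean tends to $1/2-\sigma$ as well. Subtracting the two cases of
\eqref{littlewood}, we find that
\[
\sum_{0<\gamma_X\le T,\ \beta_X>0}\min(\beta_X,\tfrac14)
=\Big(\frac14+o(1)\Big)N_X(T).
\]
Hence only $o(T\log X)$ zeros have $\beta_X\le0$.

Let $n(t)$ be the number of zeros with $0<\beta_X<1/2-\delta$ and
$|\gamma_X-t|\le1$. It remains to prove that $\int_0^Tn(t)\,dt=o(T\log X)$. The
function $G_t$ is entire and is bounded in $\Re w\ge0$. The Poisson--Jensen
inequality for this half-plane gives
\[
\sum_{\substack{G_t(w)=0\\ \Re w>0}}\log\bigg|\frac{1+\overline w}{1-w}\bigg|
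\le\frac1\pi\int\frac{\log^+|G_t(iu)|}{1+u^2}\,du-\log|G_t(1)|.
\]
The left side is $\gg\delta n(t)$. By the mean value theorem for Dirichlet
polynomials and the concavity of the logarithm,
\[
\int_0^T\log^+|G_t(iu)|\,dt\ll T\log\log X
\]
uniformly in $u$. By Theorem~\ref{size} with $\sigma=-1/2$, we have
$|G_t(1)|\ge1/\log X$ outside a set of measure $o(T)$. On that set we use
$n(t)\ll\log X$. Altogether,
\[
\int_0^Tn(t)\,dt\ll\delta^{-1}T\log\log X+o(T\log X)=o(T\log X).\qedhere
\]
\end{proof}

This answers the question of Gonek and Ledoan, and in a wider range of $\sigma$
than they proposed.

\begin{corollary}\label{question}
Under the hypotheses of Theorem~\ref{zeros},
\[
\sum_{\substack{0<\gamma_X\le T\\ \beta_X>\sigma}}(\beta_X-\sigma)
\sim\Big(\frac12-\sigma\Big)\frac T{2\pi}\log X
\]
uniformly for $\sigma\le1/2-\psi\log\log X/\log X$.
\end{corollary}

\begin{proof}
By \eqref{right}, the sum is at most $(1/2-\sigma)N_X(T)+O(T\log\log X)$. By
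Theorem~\ref{zeros} with $\sqrt\psi$ in place of $\psi$, it contains
$(1+o(1))N_X(T)$ terms of size $(1+o(1))(1/2-\sigma)$.
\end{proof}

Two questions remain open. The constant in Theorem~\ref{size} comes from
compactness, and our argument does not control very small values well enough to
decide whether
\[
\frac1T\int_0^T\log|F_X(\sigma+it)|\,dt
=\Big(\frac12-\sigma\Big)\log X-\frac14\log\LL+O(1)
\]
for fixed $\sigma<1/2$. Also, Theorem~\ref{size} shows that the distributions
of $\LL^{1/4}X^{-1/2}F_X(it)$ form a tight family, and that no limit of them
has an atom at $0$. When $X$ is a fixed power of $T$ with exponent between $0$
and $1$, is the limit the law found in \cite{GW} for the random model?

\end{document}
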